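\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Frac}{\mathrm{Frac}\,}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\mdeg}{\mathrm{mdeg}}
\newcommand{\Kh}{\widehat{K}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\St}{\widetilde{\mathcal{S}}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Invariant types and Totaro's question for quadratic forms}
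\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the index of a quadratic form, or of a Galois cohomology class,
with the least degree of a splitting field. A splitting field has types at
toric valuations, and the Galois action on these types obstructs the existence
of small splitting fields. As an application, Totaro's question has a negative
answer for quadratic forms and for all split simple groups of type $B_n$ or
$D_n$ with $n\geq 9$. Moreover, the least degree admits no bound in terms of
the index.
\end{abstract}

\maketitle

\noindent{\bf Keywords:} Quadratic forms, Torsors, Zero-cycles, Galois
cohomology, Henselian fields, Toric varieties.

\tableofcontents

\section*{Introduction}

This article studies the degrees of the fields that split a quadratic form. It
applies an argument resembling the method of types of \cite{Zi} to a descent problem which is not
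considered there.
\medskip

Let $X$ be a torsor under a connected linear algebraic group over a field $F$.
Write $\ind(X)$ for the greatest common divisor, and $\mdeg(X)$ for the
minimum, of the degrees of the finite extensions over which $X$ is trivial.
Totaro asked in \cite[Question 0.2]{To} whether a homogeneous variety with a
zero-cycle of degree $d$ has a closed \'etale point of degree dividing $d$. For
torsors in characteristic zero, this is the question whether
\begin{equation}\tag{$\ast$}
\mdeg(X)=\ind(X).
\end{equation}
For $\mathrm{PGL}_n$, the equality $(\ast)$ is the existence of maximal
subfields in division algebras. For the split orthogonal and spin groups, it
asks whether a quadratic form becomes hyperbolic over an extension whose degree
is its index. When the index is $1$, this is Springer's theorem on extensions
of odd degree.
\medskip

Positive answers in other cases were obtained by Garibaldi and Hoffmann
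\cite{GH}, and by Black and Parimala \cite{BP}. Florence \cite{Fl} and Parimala
\cite{Pa} found counterexamples among homogeneous spaces with nontrivial
stabilizers. Gordon-Sarney and Suresh \cite{GS} found counterexamples among
torsors, under groups that are not split. Recently, Ofek, Reichstein and Scavia
\cite{ORS} proved $(\ast)$ over $k((t_1))\cdots((t_r))$, for groups coming from
the algebraically closed field $k$. We know of no earlier counterexample for
quadratic forms, or for a split simply connected group. We prove:

\begin{thm*}[cf.\ Theorem \ref{ThmFour}]
Let $k$ be algebraically closed of characteristic zero. Each of the following
objects exists with index $4$ and with least splitting degree $8$:
\begin{enumerate}
\item a triple of quaternion algebras over $k(z_1,\dots,z_4)$;
\item a class in $H^3(k(z_1,\dots,z_7),\ZZ/2\ZZ)$;
\item an $18$-dimensional quadratic form in $I^3(k(z_1,\dots,z_7))$.
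\end{enumerate}
\end{thm*}

One might still hope for a bound on $\mdeg$ that depends only on $\ind$. There
is none:

\begin{thm*}[cf.\ Theorem \ref{ThmGap}]
Let $p$ be a prime and $\ell\neq p$ an odd prime. Over a purely transcendental
extension $F$ of $k$, there is a class in $H^{\ell+2}(F,\ZZ/p\ZZ)$ with index
$p^3$ and least splitting degree $p^3\ell$. There is also a quadratic form with
index $8$ and least splitting degree $8\ell$.
\end{thm*}

The consequences for split groups are collected in Theorem \ref{ThmGroups}.
\medskip

Let us describe the method. In \cite{Zi}, Zidani computes a kernel in the
Galois cohomology of a henselian field by replacing the facets of a building
with their types. All that remains is a finite set with a Galois action, whose
invariant elements give the answer. Our argument resembles this strategy, though none of his
theorems enters our proofs.

Our objects are defined over $F=K^\Theta$, where $K$ is the function field of a
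torus and $\Theta$ is cyclic of prime order $\ell$. At a valuation of $K$, an
extension $L/F$ has finitely many \emph{types}, which record the monomials that
become $p$-th powers. We arrange that the types of small splitting fields fall
into classes which $\Theta$ permutes freely.

The difficulty, absent over a henselian base, is that $\Theta$ moves the
valuation as well as the types. We therefore follow the types along the faces
of a polytope of valuations. In the simplest case, the number of types in each
class does not change along an edge. It is then $\Theta$-invariant, so that
\begin{equation}\tag{$\ast'$}
\ell \ \text{ divides }\ [L:F].
\end{equation}
In general, $(\ast')$ follows from a theorem of Borsuk--Ulam type on a higher
skeleton of the polytope (cf.\ Theorem \ref{ThmObs}).

Two ingredients come from elsewhere. Bounding splitting fields by abelian
inertia groups at a single valuation goes back to Amitsur, and was developed
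for torsors by Reichstein and Youssin \cite{RY}. The topological lemma is a
chain-level form of a theorem of Dold \cite{Do}.
\medskip

We end with a word on the hypotheses. Characteristic zero ensures that all the
covers below are tamely ramified. No assumption is made on the splitting
fields; in particular, they need not be Galois.

\section*{Notation and conventions}

The field $k$ is algebraically closed of characteristic zero, $p$ is a prime,
and $\ell\neq p$ is an odd prime. We fix $\mu_p\cong\ZZ/p\ZZ$ and write
$H^d(-)$ for $H^d(-,\ZZ/p\ZZ)$.
\medskip

A \emph{splitting field} of a cohomology class, of a family of algebras, or of
a quadratic form of even dimension is a finite extension over which it becomes
respectively zero, split, or hyperbolic. The numbers $\ind$ and $\mdeg$ are
defined as above. We use the homomorphisms $e_d\colon I^d(-)\to
H^d(-,\ZZ/2\ZZ)$ sending a Pfister form to its symbol \cite{OVV}.
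\medskip

Throughout, $\Theta=\langle\theta\rangle$ is cyclic of order $\ell$ and acts
faithfully on a lattice $M$ of rank $n$. We put
$$K=k(M),\qquad F=K^\Theta,\qquad V=M/pM .$$
Elements of $M$ are viewed as monomials in $K$. As $-1$ is a $p$-th power, the
cup product gives an equivariant map $\Lambda^dV\to H^d(K)$. A subspace
$U\subset V$ \emph{kills} $\alpha\in\Lambda^dV$ if the image of $\alpha$ in
$\Lambda^d(V/U)$ is zero.

\section{Some reminders on henselian fields and toric varieties}

We start with the local criterion for splitting.

\begin{lem}\label{Local}
Let $u_1,\dots,u_n$ be a basis of $M$ and $\Kh=k((u_1))\cdots((u_n))$. Let
$K'/\Kh$ be finite, and let $U$ be the kernel of $V\to K'^\times/K'^{\times p}$.
\begin{enumerate}
\item The integer $p^{\dim U}$ divides $[K':\Kh]$.
\item An element $\alpha\in\Lambda^dV$ vanishes in $H^d(K')$ if and only if $U$
kills $\alpha$.
\end{enumerate}
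\end{lem}

\begin{proof}
${}$
\begin{enumerate}
\item We have $V=\Kh^\times/\Kh^{\times p}$, so this is Kummer theory.
\item The absolute Galois group of $K'$ is open in $\widehat{\ZZ}^n$, hence
isomorphic to it. Thus $H^d(K')=\Lambda^d(K'^\times/K'^{\times p})$, and
$\Lambda^d(V/U)$ injects into this group.\qedhere
\end{enumerate}
\end{proof}

Next we recall how objects descend from $K$ to $F$.

\begin{lem}\label{Descent}
Let $L/F$ be finite and let $LK$ be a compositum.
\begin{enumerate}
\item The map $H^d(F)\to H^d(K)^\Theta$ is bijective, and $H^d(L)\to H^d(LK)$
is injective.
\item A $\Theta$-invariant Witt class in $I^d(K)$ comes from $I^d(F)$.
Anisotropic forms over $L$ stay anisotropic over $LK$.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $[LK:L]$ is $1$ or $\ell$.
\begin{enumerate}
\item This follows from restriction and corestriction.
\item The transfer along the trace maps $I^d(K)$ to $I^d(F)$
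\cite[\S 21]{EKM}. The transfer of an invariant class $q$ restricts to
$\ell q$, which equals $q$ because $-1$ is a square. The last assertion is
Springer's theorem.\qedhere
\end{enumerate}
\end{proof}

We will therefore regard a $\Theta$-invariant element of $\Lambda^dV$ as a
class in $H^d(F)$.
\medskip

Finally, we need suitable compactifications of the torus $\Spec k[M]$.

\begin{lem}\label{Toric}
Let $h\in k[M]$ be nonzero. There is a smooth projective toric variety $Z$ with
function field $K$, to which the action of $\Theta$ extends, such that $h$ is a
monomial times a unit at each point fixed by the torus.
\end{lem}

\begin{proof}
Take the Minkowski sum of the $\Theta$-translates of the Newton polytope of $h$
and of a $\Theta$-stable lattice polytope of dimension $n$. Its normal fan is
projective and $\Theta$-stable. Such a fan has a smooth projective
$\Theta$-stable subdivision \cite{CTHS}; let $Z$ be the associated variety. On
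each maximal cone, one exponent of $h$ is minimal. The quotient of $h$ by that
monomial is a unit at the corresponding fixed point.
\end{proof}

Let $\Sc$ be the set of generic points of the torus orbits in $Z$. We write
$z\leq z'$ if $z$ lies in the closure of $z'$, and $\dim z$ for the dimension
of the closure of $z$. Let $\Sc_s$ be the subset where $\dim z\leq s$. Since $Z$
is projective, $\Sc$ is the poset of faces of a polytope of dimension $n$. The
order complex of $\Sc_s$ is the barycentric subdivision of its $s$-skeleton.
Consequently:
\begin{equation}\label{Acyclic}
\text{the reduced homology of $\Sc_s$ vanishes in degrees $<s$.}
\end{equation}

\section{Types of a finite extension}

Fix an extension $L/F$ of degree $m$. Let $K_p$ be obtained from $K$ by
adjoining the $p$-th roots of all monomials. Choose a finite Galois extension
$E/F$ containing $L$ and $K_p$, and put
$$\Gamma=\Gal(E/F),\qquad \Gamma_0=\Gal(E/K),\qquad
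A=\Gal(K_p/K)=\Hom(V,\mu_p).$$
We denote by $\rho\colon\Gamma_0\to A$ the restriction, and by $\bar g$ the
image in $\Theta$ of $g\in\Gamma$.
\medskip

Choose $h\neq 0$ such that $E/K$ is unramified over $k[M][1/h]$, and take $Z$
as in Lemma \ref{Toric}. Let $Y$ be the normalization of $Z$ in $E$. The group
$\Gamma$ acts on $Y$. Let $\St$ and $\St_s$ be the preimages of $\Sc$ and
$\Sc_s$ in $Y$, ordered in the same way. For $y\in\St$, let
$I_y\subset\Gamma_0$ be the inertia group.

\begin{lem}\label{Cover}
Let $y\in\St$ lie over $z\in\Sc$.
\begin{enumerate}
\item For each $z'\geq z$ in $\Sc$, exactly one $y'\geq y$ lies over $z'$.
\item Every chain of $\Sc$ lifts to $\St$, and any two lifts are conjugate
under $\Gamma_0$.
\item If $y\leq y'$, then $I_{y'}\subset I_y$.
\item The subgroup $\rho(I_y)$ has index $p^{\dim z}$ in $A$.
\item Suppose $\dim z=0$, and form $\Kh$ with the toric coordinates at $z$.
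There is a compositum $E\Kh$ such that $\Gal(E\Kh/\Kh)=I_y$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a basis $u_1,\dots,u_n$ of $M$ such that $u_1,\dots,u_c$ are regular
parameters at $z$ and the other $u_i$ are units; here $c=n-\dim z$. Let $R$ and
$R_y$ be the strict henselizations of $\Oc_{Z,z}$ and $\Oc_{Y,y}$. Then $R_y$
is a normal domain, finite over $R$, and $\Gal(\Frac R_y/\Frac R)=I_y$.

The point $z$ specializes to a fixed point of the torus, so $h$ is a monomial
times a unit in $R$. Hence $R_y$ is \'etale over $R$ away from
$u_1\cdots u_c=0$. By Abhyankar's lemma \cite[XIII, 5.3]{SGA1}, there is an
integer $e$ such that
$$R_y\subset R':=R[u_1^{1/e},\dots,u_c^{1/e}].$$
\begin{enumerate}
\item Near $z$, the closure of $z'$ is defined by the $u_i$ with $i$ in a
subset $J$ of $\{1,\dots,c\}$. The primes of $R'$ over $z'$ are the minimal
primes of $R'/(u_i^{1/e})_{i\in J}$. This ring is regular and local, so there
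is only one. The map $\Spec R'\to\Spec\Oc_{Y,y}$ is surjective, and the claim
follows.
\item The group $\Gamma_0$ is transitive on the lifts of the least element of
the chain. By (1), such a lift extends uniquely to a lift of the chain.
\item An element of $I_{y'}$ acts trivially on the reduced closure of $y'$,
which contains $y$.
\item The units of $R$ are $p$-th powers, whereas $u_1,\dots,u_c$ are
independent modulo $p$-th powers in $\Frac R$. Thus $\rho(I_y)$ is the
annihilator of the span of $u_{c+1},\dots,u_n$.
\item We have $R\subset k[[u_1,\dots,u_n]]\subset\Kh$. Adjoining all the
$u_i^{1/e}$ gives an extension of degree $e^n$, both over $\Frac R$ and over
$\Kh$. Therefore $\Frac R_y=E\cdot\Frac R$ is linearly disjoint from $\Kh$ over
$\Frac R$.\qedhere
\end{enumerate}
\end{proof}

Let $\Omega$ be the set of the $m$ embeddings of $L$ into $E$ over $F$. For
$\iota\in\Omega$, put $H_\iota=\Gal(E/\iota(L)K)$. This subgroup has index at
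most $m$ in $\Gamma_0$.

\begin{defn}
The \textbf{type} of $L$ at $(y,\iota)\in\St\times\Omega$ is the subspace
$$U(y,\iota)=\rho(I_y\cap H_\iota)^\perp\subset V .$$
\end{defn}

Types have the following properties.

\begin{prop}\label{Types}
Let $y,y'\in\St$ and $\iota\in\Omega$.
\begin{enumerate}
\item We have $U(gy,g\iota)=\bar g\,U(y,\iota)$ for all $g\in\Gamma$.
\item If $y\leq y'$, then $U(y,\iota)\subset U(y',\iota)$.
\item We have $\dim U(y,\iota)\leq\dim y+\log_pm$.
\item If $\dim y=0$ and $L$ splits $\alpha\in(\Lambda^dV)^\Theta$, then
$U(y,\iota)$ kills $\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
${}$
\begin{enumerate}
\item Conjugation by $g$ sends $I_y\cap H_\iota$ to $I_{gy}\cap H_{g\iota}$.
Moreover $\rho(g\gamma g^{-1})(\bar gv)=\rho(\gamma)(v)$ for
$\gamma\in\Gamma_0$ and $v\in V$.
\item This follows from Lemma \ref{Cover}(3).
\item The index of $I_y\cap H_\iota$ in $I_y$ is at most $m$. Now apply Lemma
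\ref{Cover}(4).
\item Put $K'=\iota(L)\Kh$, inside the compositum of Lemma \ref{Cover}(5). Then
$\Gal(E\Kh/K')=I_y\cap H_\iota$. Hence $U(y,\iota)$ consists of the classes of
the monomials that are $p$-th powers in $K'$. Since $K'$ splits $\alpha$, Lemma
\ref{Local}(2) applies.\qedhere
\end{enumerate}
\end{proof}

\section{Theoretical results: the obstruction}

Fix $\alpha\in(\Lambda^dV)^\Theta$. For integers $r\geq 0$ and $1\leq s\leq n$,
let $\Uc(r,s)$ be the set of subspaces of $V$ of dimension at most $r+s$ which
contain a subspace of dimension at most $r$ killing $\alpha$. This is a finite
poset under inclusion, and $\Theta$ acts on it.

\begin{defn}
An \textbf{$(r,s)$-labelling} of $\alpha$ is an equivariant order-preserving
map $\lambda\colon\Uc(r,s)\to\Pc$, where $\Pc$ is a finite poset on which
$\Theta$ acts freely, and in which every chain has at most $s$ elements.
\end{defn}

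For a finite poset $\Pc$, let $C_i(\Pc)$ be the $\FF_\ell$-vector space with
basis the chains $x_0<\dots<x_i$. It carries the usual boundary $\partial$ and
the augmentation $\varepsilon\colon C_0(\Pc)\to\FF_\ell$. An order-preserving
map induces a map of complexes, in which a chain whose image has a repetition
is sent to zero.
\medskip

We need the following version of Dold's theorem.

\begin{lem}\label{Dold}
Let $f\colon C\to D$ be a map of augmented complexes of
$\FF_\ell[\Theta]$-modules, except that $\varepsilon f=m\varepsilon$ for some
integer $m$. Suppose that the reduced homology of $C$ vanishes in degrees $<s$,
that each $D_i$ is free, and that $D_i=0$ for $i\geq s$. Then $\ell$ divides
$m$.
\end{lem}

\begin{proof}
Put $\tau_i=\theta-1$ for $i$ even, and
$\tau_i=1+\theta+\dots+\theta^{\ell-1}$ for $i$ odd. Then
$\tau_{i+1}\tau_i=0$, and on a free module the kernel of $\tau_i$ is the image
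of $\tau_{i+1}$.

Choose $c_0\in C_0$ with $\varepsilon(c_0)=1$. By the hypothesis on $C$, we can
choose successively $c_1,\dots,c_s$ with $\partial c_{i+1}=\tau_ic_i$. We
construct $b_i\in D_i$, by descending induction, such that
$$f(c_i)=\partial b_{i+1}+\tau_{i+1}b_i .$$
For $i=s$, take $b_s=b_{s+1}=0$. Suppose that the relation holds for $i+1$.
Applying $\partial$ to it gives $\tau_i\bigl(f(c_i)-\partial b_{i+1}\bigr)=0$,
which provides $b_i$.

For $i=0$ we obtain
$m=\varepsilon f(c_0)=\varepsilon(\tau_1b_0)=\ell\,\varepsilon(b_0)=0$ in
$\FF_\ell$.
\end{proof}

All our examples rest on the next theorem.

\begin{thm}\label{ThmObs}
Let $L/F$ be a splitting field of $\alpha$, of degree $m$.
\begin{enumerate}
\item If every subspace killing $\alpha$ has dimension at least $e$, then $p^e$
divides $m$.
\item If $\alpha$ has an $(r,s)$-labelling and $m<p^{r+1}$, then $\ell$ divides
$m$.
\end{enumerate}
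\end{thm}

\begin{proof}
${}$
\begin{enumerate}
\item The algebra $L\otimes_F\Kh$ is a product of fields that split $\alpha$.
By Lemma \ref{Local}, each of them has degree divisible by $p^e$ over $\Kh$.

\item Let $y\in\St_s$ and $\iota\in\Omega$. As $Y\to Z$ is finite, there is
$y_0\leq y$ in $\St$ with $\dim y_0=0$. By Proposition \ref{Types}, the
subspace $U(y_0,\iota)$ kills $\alpha$, has dimension at most $r$, and lies in
$U(y,\iota)$. The latter has dimension at most $r+s$, so it belongs to
$\Uc(r,s)$. We thus obtain order-preserving maps
$$\lambda_\iota\colon\St_s\to\Pc,\qquad y\mapsto\lambda(U(y,\iota)).$$

Consider the map of complexes
$$\tilde f=\sum_{\iota\in\Omega}(\lambda_\iota)_*\colon C(\St_s)\to C(\Pc).$$
Since $\Gamma$ permutes $\Omega$, Proposition \ref{Types}(1) gives
$\tilde f(gc)=\bar g\tilde f(c)$ for all $g\in\Gamma$. In particular
$\tilde f$ is $\Gamma_0$-invariant. By Lemma \ref{Cover}(2), the complex of
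$\Gamma_0$-coinvariants of $C(\St_s)$ is $C(\Sc_s)$. So $\tilde f$ induces a
$\Theta$-equivariant map of complexes
$$f\colon C(\Sc_s)\to C(\Pc),\qquad\text{with }\ \varepsilon f=m\varepsilon .$$

An element of $\Theta$ that fixes a chain of $\Pc$ fixes each of its elements.
Hence the modules $C_i(\Pc)$ are free, and they vanish for $i\geq s$. We
conclude by \eqref{Acyclic} and Lemma \ref{Dold}.\qedhere
\end{enumerate}
\end{proof}

\begin{rmk}
For $s=1$, the poset $\Pc$ is just a set. The proof then says that
$\sum_\iota[\lambda(U(y,\iota))]$ is the same at all vertices of the polytope,
and is therefore $\Theta$-invariant. This is the form in which the argument is
closest to \cite{Zi}.
\end{rmk}

\section{The case of index four}

In this section $p=2$ and $\ell=3$. Let $M_1$ have basis $a_1,b_1,a_2,b_2$,
and let $M_2$ have basis $t_1,t_2,t_3$. In additive notation, set
$$\theta a_i=b_i,\qquad\theta b_i=-a_i-b_i,\qquad\theta t_j=t_j .$$
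Put $M=M_1\oplus M_2$, $V_i=M_i/2M_i$ and $F_1=k(M_1)^\Theta$. Thus
$F=F_1(t_1,t_2,t_3)$.

The field $F_1$ is purely transcendental of degree $4$ over $k$. Indeed,
$k(M_1)$ is the function field of $\mathbb{P}^2\times\mathbb{P}^2$, with
$\theta$ permuting the coordinates of each factor cyclically. After
diagonalizing this action, the invariants are generated by a lattice of
monomials.
\medskip

Put $a_3=a_1+a_2$ and $b_3=b_1+b_2$ in $V_1$. We consider the
$\Theta$-invariant elements
$$\beta_i=a_i\wedge b_i\quad(i=1,2,3),\qquad
\alpha=t_1\wedge\beta_1+t_2\wedge\beta_2+t_3\wedge\beta_3 .$$
We also consider two triples of planes in $V_1$:
$$W_i=\langle a_i,b_i\rangle\quad(i=1,2,3),$$
$$P_1=\langle a_1,a_2\rangle,\qquad P_2=\langle b_1,b_2\rangle,\qquad
P_3=\langle a_1+b_1,\,a_2+b_2\rangle .$$
Within each triple, any two planes are complementary. The group $\Theta$
stabilizes each $W_i$, and permutes the $P_j$ cyclically.

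\begin{lem}\label{Planes}
The subspaces of $V$ of dimension at most $2$ that kill $\alpha$ are exactly
$P_1$, $P_2$ and $P_3$.
\end{lem}

\begin{proof}
A subspace of $V_1$ kills $\beta_i$ if and only if it meets $W_i$ nontrivially.
Each $P_j$ meets every $W_i$, so it kills $\alpha$.

Conversely, let $U$ kill $\alpha$, with $\dim U\leq 2$. Let $U'=U\cap V_1$, and
let $U''$ be the projection of $U$ to $V_2$, so that
$\dim U'+\dim U''\leq 2$. Let $\mu$ be a linear form on $V$ that vanishes on
$V_1+U$. Contracting $\alpha$ with $\mu$ shows that $U'$ kills
$\sum_i\mu(t_i)\beta_i$. The $\beta_i$ are linearly independent. Therefore $U'$
kills a subspace of dimension $3-\dim U''$ of
$\langle\beta_1,\beta_2,\beta_3\rangle$.

This excludes $U'=0$. If $\dim U'=1$, then $U'$ kills a subspace of dimension
at least $2$, which must contain an element other than $0$ and the $\beta_i$.
The four such elements, namely the $\beta_i+\beta_j$ with $i\neq j$ and
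$\beta_1+\beta_2+\beta_3=a_1\wedge b_2+a_2\wedge b_1$, have rank $4$. None of
them is killed by a line.

Hence $U=U'$ is a plane in $V_1$ that meets every $W_i$. It is spanned by
nonzero vectors $w_1\in W_1$ and $w_2\in W_2$ with $w_1+w_2\in W_3$. This
forces $U$ to be one of the $P_j$.
\end{proof}

By Lemma \ref{Descent}, each $\beta_i$ comes from a class in $H^2(F_1)$. A
cubic extension does not change the index of such a class, so it is the class
of a quaternion algebra $Q_i$ over $F_1$. Let $N_i$ be the norm form of $Q_i$,
and define
$$q=\sum_{i=1}^3\pf{t_i}\,N_i+N_1N_2\ \in I^3(F).$$
We have $e_3(q)=\alpha$.

Over $K$, the class of $N_i$ is $\sum_{v\in W_i}\langle v\rangle$ and that of
$N_1N_2$ is $\sum_{v\in V_1}\langle v\rangle$. Equal terms cancel in pairs.
What remains of $q$ is the $12$ elements of the cosets $t_i+W_i$, together with
the $6$ elements of $V_1$ outside $W_1\cup W_2\cup W_3$. By Springer's theorem,
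$q$ is represented over $F$ by a form of dimension $18$, which we still denote
by $q$.

\begin{thm}\label{ThmFour}
The triple $(Q_1,Q_2,Q_3)$ over $F_1$, the class $\alpha\in H^3(F)$ and the
form $q$ all satisfy $\ind=4$ and $\mdeg=8$.
\end{thm}

\begin{proof}
A splitting field of the triple yields a splitting field of $q$ of the same
degree, and a splitting field of $q$ splits $\alpha$. It is therefore enough to
construct splitting fields for the triple, and to bound from below those of
$\alpha$.

A compositum of quadratic subfields of the three $Q_i$ is a splitting field of
degree at most $8$. The field $k(M_1)(\sqrt{a_1},\sqrt{a_2})$ is a splitting
field of degree $12$ over $F_1$.

Now let $L$ split $\alpha$, with $[L:F]=m$. By Lemma \ref{Planes} and Theorem
\ref{ThmObs}(1), $m$ is divisible by $4$. An element of $\Uc(2,1)$ contains one
of the $P_j$. It contains only one, because its dimension is at most $3$.
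Sending it to this plane defines a $(2,1)$-labelling with values in the set
$\{P_1,P_2,P_3\}$. By Theorem \ref{ThmObs}(2), $m\neq 4$.

Thus the least degree is $8$, and the index is $\gcd(8,12)=4$.
\end{proof}

\section{The case of index \texorpdfstring{$p^3$}{p3}}

We return to arbitrary $p$ and $\ell$. Let $\Phi$ be the set of maps
$\ZZ/\ell\ZZ\to\{1,2,3\}$, with the action $(\theta\phi)(a)=\phi(a-1)$. Let
$M=M_1\oplus M_2$, where:
\begin{itemize}
\item $M_1$ has basis $x_{a,i}$, for $a\in\ZZ/\ell\ZZ$ and $1\leq i\leq 3$;
\item $M_2$ has basis $t_{\phi,j},\,t'_{\phi,j}$, for $\phi\in\Phi$ and
$1\leq j\leq 2\ell+1$.
\end{itemize}
Let $\theta$ send $x_{a,i}$ to $x_{a+1,i}$, and act on the basis of $M_2$
through $\Phi$. Since $\theta$ permutes the variables, diagonalizing it shows
again that $F$ is purely transcendental over $k$.
\medskip

Write $V_i=M_i/pM_i$, and define
$$\xi_\phi=x_{0,\phi(0)}\wedge\dots\wedge x_{\ell-1,\phi(\ell-1)},\qquad
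\omega_\phi=\sum_jt_{\phi,j}\wedge t'_{\phi,j},\qquad
\alpha=\sum_{\phi\in\Phi}\omega_\phi\wedge\xi_\phi .$$
An $\ell$-cycle is an even permutation, so $\alpha\in\Lambda^{\ell+2}V$ is
$\Theta$-invariant.

For $J\subset\ZZ/\ell\ZZ$, let $P_J\subset V_1$ be the span of the $x_{a,i}$
with $a\in J$. For a subspace $U\subset V$, let $U_1$ and $U_2$ be its
projections to $V_1$ and $V_2$, and put
$$\delta_U(J)=|J|-\dim\,(P_J+U_1)/U_1 .$$

\begin{lem}\label{Deficient}
If $U$ kills $\alpha$ and $\dim U\leq 2\ell$, then $\delta_U(J)>0$ for some
$J$.
\end{lem}

\begin{proof}
The larger subspace $U_1\oplus U_2$ also kills $\alpha$. This means that
$$\sum_\phi\bar\omega_\phi\otimes\bar\xi_\phi=0\quad\text{in}\quad
\Lambda^2(V_2/U_2)\otimes\Lambda^\ell(V_1/U_1).$$
A nontrivial linear combination of the $\omega_\phi$ has rank at least
$4\ell+2$. Passing to $V_2/U_2$ lowers the rank by at most
$2\dim U_2\leq 4\ell$. So the $\bar\omega_\phi$ are linearly independent, and
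every $\bar\xi_\phi$ is zero.

In other words, the images in $V_1/U_1$ of the $\ell$ sets
$\{x_{a,1},x_{a,2},x_{a,3}\}$ have no linearly independent system of
representatives. By Rado's theorem \cite{Ra}, this happens only if, for some
$J$, the sets indexed by $J$ span a space of dimension less than $|J|$.
\end{proof}

We now turn these sets $J$ into a labelling. The monotonicity argument below is
a standard one for submodular functions \cite{Top}.

\begin{prop}\label{Labelling}
${}$
\begin{enumerate}
\item For every $U$, there is a smallest set $\lambda(U)$ at which $\delta_U$
attains its maximum.
\item If $U\subset U'$, then $\lambda(U)\subset\lambda(U')$.
\item If $U$ kills $\alpha$ and $\dim U\leq 2\ell$, then $\lambda(U)$ is
nonempty and $2|\lambda(U)|+1\leq\dim U$.
\item The map $\lambda$ is an $(\ell+1,\ell-1)$-labelling of $\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
${}$
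\begin{enumerate}
\item The formula for the dimension of a sum of subspaces gives
$$\delta_U(J\cap J')+\delta_U(J\cup J')\geq\delta_U(J)+\delta_U(J').$$
So the maximizing sets are stable under intersection.

\item The difference
$\delta_{U'}(J)-\delta_U(J)=\dim\bigl((P_J+U_1)\cap U'_1\bigr)/U_1$ is
nondecreasing in $J$. For $J=\lambda(U)$ and $J'=\lambda(U')$, we deduce
\begin{align*}
\delta_U(J)-\delta_U(J\cap J')&\leq\delta_{U'}(J)-\delta_{U'}(J\cap J')\\
&\leq\delta_{U'}(J\cup J')-\delta_{U'}(J')\leq 0 .
\end{align*}
Thus $J\cap J'$ maximizes $\delta_U$, and so $J\subset J'$.

\item Put $J=\lambda(U)$. Lemma \ref{Deficient} gives $\delta_U(J)\geq 1$, so
$J$ is nonempty. As $\dim P_J=3|J|$, we get
$$\dim U\geq\dim(P_J\cap U_1)=2|J|+\delta_U(J)\geq 2|J|+1 .$$

\item The elements of $\Uc(\ell+1,\ell-1)$ kill $\alpha$ and have dimension at
most $2\ell$. By (3), $\lambda$ sends them into the poset of nonempty proper
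subsets of $\ZZ/\ell\ZZ$. The group $\Theta$ acts freely on this poset because
$\ell$ is prime, and its chains have at most $\ell-1$ elements. The map
$\lambda$ is equivariant by construction, and preserves the order by
(2).\qedhere
\end{enumerate}
\end{proof}

When $p=2$, we also consider the $\Theta$-invariant Witt class
$$\sum_{\phi,j}\pf{t_{\phi,j},\,t'_{\phi,j},\,x_{0,\phi(0)},\dots,
x_{\ell-1,\phi(\ell-1)}}\ \in I^{\ell+2}(K).$$
By Lemma \ref{Descent}, it comes from a form $q_\ell$ in $I^{\ell+2}(F)$, and
$e_{\ell+2}(q_\ell)=\alpha$.

\begin{thm}\label{ThmGap}
The class $\alpha\in H^{\ell+2}(F)$ satisfies $\ind(\alpha)=p^3$ and
$\mdeg(\alpha)=p^3\ell$. For $p=2$, the same holds for the form $q_\ell$.
\end{thm}

\begin{proof}
Let $L$ split $\alpha$, with $[L:F]=m$. By Proposition \ref{Labelling}(3),
every subspace killing $\alpha$ has dimension at least $3$. So $p^3$ divides
$m$, by Theorem \ref{ThmObs}(1). If $m<p^{\ell+2}$, then $\ell$ divides $m$, by
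Proposition \ref{Labelling}(4) and Theorem \ref{ThmObs}(2). As
$p^3\ell<p^{\ell+2}$, we have $m\geq p^3\ell$ in all cases. These conclusions
apply to the splitting fields of $q_\ell$, since they split $\alpha$.

On the other hand, each symbol in $\alpha$, and each Pfister form in the
definition of $q_\ell$, has one of the $x_{0,i}$ as a slot. Hence
$K(x_{0,1}^{1/p},x_{0,2}^{1/p},x_{0,3}^{1/p})$ is a splitting field, of degree
$p^3\ell$ over $F$.

Finally, let $K_1$ be obtained from $K$ by adjoining $p$-th roots of all the
$x_{a,i}$. The group $\Theta$ acts on $K_1$ by permuting these roots. By Lemma
\ref{Descent}, the field $K_1^\Theta$ is a splitting field, and its degree over
$F$ is $p^{3\ell}$. The index therefore divides
$\gcd(p^3\ell,p^{3\ell})=p^3$.
\end{proof}

\section{Application: the case of split classical groups}

It remains to translate these results into statements about torsors.

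\begin{lem}\label{Torsors}
Let $G$ be a split almost simple group over $k$.
\begin{enumerate}
\item A $G$-torsor has the same splitting fields as the induced torsor under
the adjoint group $G^{\mathrm{ad}}$.
\item Suppose that $G$ has type $B_N$ or $D_N$, and let $q\in I^3(F)$ be a form
of dimension at most $2N$. There is a $G$-torsor over $F$ with the same
splitting fields as $q$.
\end{enumerate}
\end{lem}

\begin{proof}
${}$
\begin{enumerate}
\item A class in the kernel of $H^1(L,G)\to H^1(L,G^{\mathrm{ad}})$ comes from
the centre of $G$. The centre lies in a split torus, so the class is trivial by
Hilbert's Theorem 90.
\item Adding hyperbolic planes, we may assume that $\dim q=2N$. Since $q$ lies
in $I^3(F)$, it comes from a torsor under $\mathrm{Spin}_{2N}$. Push this
torsor forward to $G$, through $\mathrm{Spin}_{2N+1}$ in type $B_N$.

If $q_L$ is hyperbolic, the induced $\mathrm{SO}_{2N}$-torsor is trivial over
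$L$. So is the adjoint torsor, and hence the $G$-torsor by (1).

Conversely, suppose that the $G$-torsor is trivial over $L$. In type $D_N$, the
form $q_L$ is similar to a hyperbolic form. In type $B_N$, the form
$q_L\perp\langle 1\rangle$ is split. In both cases $q_L$ is
hyperbolic.\qedhere
\end{enumerate}
\end{proof}

We arrive at the following answer to Totaro's question.

\begin{thm}\label{ThmGroups}
Let $G$ be a split almost simple group over $k$, of any isogeny type.
\begin{enumerate}
\item If $G$ has type $A_N$ or $C_N$, then $(\ast)$ holds for all $G$-torsors.
\item If $G$ has type $B_N$ or $D_N$ with $N\geq 9$, then some $G$-torsor over
$k(z_1,\dots,z_7)$ has a zero-cycle of degree $4$ and no closed point of degree
less than $8$.
\item Let $\ell$ be an odd prime. If $G$ has type $B_N$ or $D_N$ with $N$ large
enough, then some $G$-torsor over a purely transcendental extension of $k$ has
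a zero-cycle of degree $8$ and no closed point of degree less than $8\ell$.
\end{enumerate}
\end{thm}

\begin{proof}
${}$
\begin{enumerate}
\item This case is classical, and is included for comparison. By Lemma
\ref{Torsors}(1), we may take $G$ adjoint. A torsor is then trivial exactly
when the underlying central simple algebra is split. A maximal subfield of the
associated division algebra has degree equal to the index.
\item Apply Lemma \ref{Torsors}(2) to the form $q$ of Theorem \ref{ThmFour}.
\item Apply it to the form $q_\ell$ of Theorem \ref{ThmGap}.\qedhere
\end{enumerate}
\end{proof}

\begin{rmk}
The variety of maximal totally isotropic subspaces of a form of even dimension
has a point exactly when the form is hyperbolic. So $q$ and $q_\ell$ also give
counterexamples among orthogonal Grassmannians. Likewise, Theorem
\ref{ThmFour} gives a product of three conics with a zero-cycle of degree $4$
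and no closed point of degree less than $8$. We do not decide whether $(\ast)$
holds for quadratic forms of index $2$, nor do we treat the remaining small
ranks or the exceptional groups.
\end{rmk}

\end{document}
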